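\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\w}{\mathbf{w}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title[Skewed cones and the Gaboriau--Lyons theorem]{Skewed Cones and the Gaboriau--Lyons Theorem\\ without an Invariant Measure}
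\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gaboriau--Lyons theorem, in the form due to Bowen, Hoff, and Ioana, finds a free action of $\bF_2$ inside the Bernoulli extension of any ergodic nonamenable probability measure preserving equivalence relation. We extend it to all measure class preserving relations, including those of type $\mathrm{III}_1$. More precisely, we show that every nontrivial Bernoulli extension of an ergodic nonamenable measure class preserving graph has an ergodic nonamenable spanning subforest with the same associated flow. The forest is assembled from branching random walks that are cut off by random labels skewed by the Radon--Nikodym cocycle.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $R$ be a countable Borel equivalence relation on a standard probability space $(X,\mu)$ that is measure class preserving (mcp). The Radon--Nikodym cocycle gives relative weights $\w$ to the points of each class, and these are constant exactly when $R$ is probability measure preserving (pmp). In the pmp case, nonamenability can always be traced to a free group once independent random labels are placed on the points. This is the measurable solution of the Day--von Neumann problem. Gaboriau and Lyons \cite{GL09} proved it for Bernoulli shifts of groups, and Bowen, Hoff, and Ioana \cite{BHI18} for Bernoulli extensions of ergodic pmp relations; see also \cite{Kun13,Tho16,GM17,Bow19}.

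These proofs rely on unimodular percolation and on cost, and neither is available without an invariant measure. Several replacements have been developed recently. Tserunyan and Tucker-Drob \cite{TTD25} characterized amenability of mcp forests through their nonvanishing ends. Chen, Terlov, and Tserunyan \cite{CTT22} generalized a main ingredient of \cite{GL09}: a locally finite mcp graph with at least three nonvanishing ends in each component has a nonamenable subforest. Terlov and Tim\'ar \cite{TT25} obtained invariant nonamenable forests in transitive graphs with a nonamenable, possibly nonunimodular, automorphism group. For a general mcp relation, however, there was no way to produce a many-ended graph from nonamenability alone, and to our knowledge the Gaboriau--Lyons theorem itself remained open in this setting. We prove it here (Theorem~\ref{thm:F2}), as a consequence of a stronger statement in which the forest lies inside any prescribed graphing of $R$ (Theorem~\ref{thm:forest}).

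\subsection{Skewed labels and their cones}
The form of the cutoff in our construction follows an idea of Chatterjee, Chen, and Terlov \cite{CCT26}. Instead of ranking edges by their weights or by independent uniform labels $U_e$, they rank them by the product $\w(e)^\beta(1-U_e)$, so that a good label can compensate for a bad weight. They then study the resulting spanning forests through the cones of this order, which are independent percolations cut off at a level of the weight. We use none of their theorems, but the same product defines our cutoff.

Their cones are open towards large weights, and this can merge all the infinite components even when the graph is weighted-nonamenable \cite[Theorem 3.9]{CCT26}. Our cutoff goes in the opposite direction. Each point $x$ draws a label $U_x$ and runs a finite branching random walk that is reversible with respect to $\w$. A branch is allowed to step to $y$ only if
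\begin{equation}\label{eq:skew}
\w^x(y)\,U_x\le\lambda,
\end{equation}
where $\lambda$ is small. We call the set of points so reached the \textbf{skewed cone} of $x$.

The exponent $\beta=1$ in \eqref{eq:skew} is chosen so that the probability of a climb cancels the weight ratio that appears when the walk is reversed. As a result, connection probabilities are dominated by a symmetric operator of small norm, whatever the cocycle is. On the other hand, the logarithm of the weight is diffusive along the walk, so the cutoff costs only a factor $e^{-O(\sqrt n)}$ at depth $n$, which the branching easily absorbs. The first fact makes the union of the cones tree-like, and the second makes it nonamenable.

Several other ideas are borrowed. Percolation by independent finite connected sets was brought to this problem by Bowen \cite{Bow19}; see also \cite{RR22,PR25}. Controlling connections by an operator norm goes back to \cite{BS96,BLPS01} and is studied systematically in \cite{Hut20}. Finiteness of the number of cycles through a vertex is what yields the forest in the first proof in \cite{GL09}. Our test for nonamenability is a weighted form of the edge count behind cost \cite{Gab00,Tho16}, and we obtain ergodicity by sprinkling, in the spirit of \cite{HP99}.

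\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and collects the facts that we quote, and Section~\ref{sec:main} contains the statements. The random walk is built in Section~\ref{sec:walk} and the cones in Section~\ref{sec:cones}. Section~\ref{sec:tree} shows that their clusters are spanned by a forest, and Section~\ref{sec:nonamen} that they are nonamenable. Section~\ref{sec:erg} treats ergodicity and completes the proofs.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A countable Borel equivalence relation $R$ on $(X,\mu)$ is \textbf{mcp} if the saturation of every null set is null. We discard invariant null sets without comment. The \textbf{Radon--Nikodym cocycle} assigns to $R$-related points $x,y$ a number $\w^x(y)>0$, the weight of $y$ relative to $x$. It satisfies $\w^x(y)\w^y(z)=\w^x(z)$ and is characterized by the following identity \cite[Section 8]{KM04}.

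\begin{thm}[Mass Transport Principle, MTP]
For every Borel $f:R\to[0,\infty]$,
\[
\int\sum_{y\in[x]_R}f(x,y)\,d\mu(x)=\int\sum_{y\in[x]_R}f(y,x)\,\w^x(y)\,d\mu(x).
\]
\end{thm}

We drop the superscript when a statement does not depend on it, and write $\w(C)=\sum_{y\in C}\w(y)$. A subset $C$ of a class is \textbf{heavy} if $\w(C)=\infty$. It is \textbf{nonvanishing} if infinitely many of its points have weight above some positive constant, and \textbf{vanishing} otherwise.

The relation $R$ is \textbf{amenable} if it is a.e.\ an increasing union of Borel equivalence relations with finite classes; by \cite{CFW81} this agrees with the other usual definitions. Amenability passes to subrelations and to increasing unions. A relation with vanishing classes is amenable, since one can select in each class one of the finitely many points of maximal weight. In particular, the classes of an ergodic nonamenable relation are nonvanishing.

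All graphs are Borel and locally countable. We call a graph mcp, ergodic, or amenable if its connectedness relation is. A relation is \textbf{treeable} if it is the connectedness relation of a forest. We use three standard facts from Borel combinatorics \cite{KM04,KST99}. The edges of a graph $G$ are the pairs $\{x,g_ix\}$ with $g_ix\ne x$, for some Borel involutions $g_1,g_2,\dots$. A locally finite graph has a proper Borel coloring by $\bN=\{0,1,\dots\}$. A Borel family of finite subsets of classes has a Borel maximal disjoint subfamily. All finite choices below are made using a Borel linear order.

Let $(K,\kappa)$ be a standard probability space, called \textbf{nontrivial} if $\kappa$ is not a point mass. Let $X_K$ be the space of pairs $(x,\xi)$ with $x\in X$ and $\xi\in K^{[x]_R}$, with the measure $\mu_K=\int\kappa^{[x]_R}\,d\mu(x)$. The \textbf{Bernoulli extension} $R_K$ relates $(x,\xi)$ to $(y,\xi)$ whenever $xRy$. It is mcp with the same weights, and it is amenable if $R$ is. A graph $G\subseteq R$ lifts in the same way to a graph $G_K$. Thus a Borel subgraph of $G_K$ is a random subgraph of $G$, computed from i.i.d.\ labels on each class without reference to a root. We write $\pr$ and $\E$ for probability and expectation over the labels.

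The \textbf{Maharam extension} $\wt R$ on $X\times\bR$ relates $(x,s)$ to $(y,s-\log\w^x(y))$ whenever $xRy$. Translations in $s$ act on the $\wt R$-invariant sets. This action is the \textbf{associated flow} of $R$, and it determines whether an ergodic relation has type $\mathrm{II}$ or $\mathrm{III}_\alpha$, $\alpha\in[0,1]$ \cite{Kri76}. We say that a subrelation $S\subseteq R_K$ \textbf{inherits the flow} of $R$ if every $\wt S$-invariant Borel subset of $X_K\times\bR$ is a.e.\ the lift of an $\wt R$-invariant subset of $X\times\bR$. This property depends only on the measure class of $\mu$. If $R$ is ergodic, it implies that $S$ is ergodic (consider sets of the form $B\times\bR$) and has the same associated flow.

We quote the following results. Here $\Ent$ denotes Shannon entropy, which is infinite for a space that is not purely atomic.

\begin{thm}\label{thm:quoted}\hfill
\begin{enumerate}
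\item\label{q:hopf} \textup{(\cite{Hop32}, \cite[Section 2]{DJK94})} An ergodic mcp relation $R$ with no invariant probability measure equivalent to $\mu$ is \textbf{compressible} off a null set: there is a Borel bijection $\iota:X\times\bN\to X$ with $\iota(x,j)\,R\,x$ for all $x,j$.
\item\label{q:aper} \textup{(\cite[Lemma 3.25]{JKL02})} If all $R$-classes are infinite, then some Borel automorphism of $X$ has infinite orbits contained in $R$-classes.
\item\label{q:orn} \textup{(\cite{Orn70})} If $\Ent(K)=\Ent(K')\in(0,\infty]$, then the shifts on $K^\bZ$ and $(K')^\bZ$ are isomorphic.
\item\label{q:comp} \textup{(\cite[Theorem 3.17]{JKL02}, \cite[Proposition 2.6]{CM17})} A compressible treeable relation is generated by a free Borel action of $\bF_2$.
\item\label{q:cost} \textup{(\cite[Th\'eor\`eme IV.1]{Gab00}, \cite[Proposition 14]{GL09})} An ergodic nonamenable treeable pmp relation contains the orbit relation of an essentially free ergodic pmp action of $\bF_2$.
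\end{enumerate}
\end{thm}

Outside the pmp setting a free action of $\bF_2$ need not be nonamenable, so nonamenability has to be part of the conclusion.

\begin{ex}\label{ex:boundary}
The action of $\bF_2$ on its boundary $\partial\bF_2$ with the uniform measure is essentially free, ergodic, and amenable. The product action of $\bF_2\times\bF_2$ on $\partial\bF_2\times[0,1]^{\bF_2}$ is essentially free, ergodic, and nonamenable. The first factor generates an amenable subrelation of it and of each of its Bernoulli extensions. Hence a forest that is chosen by looking only at the acting group may fail to witness nonamenability.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We begin with the statement for graphs. It makes no assumption on the degrees, the ends, or the cocycle.

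\begin{thm}\label{thm:forest}
Let $G$ be an ergodic nonamenable mcp graph on $(X,\mu)$ with connectedness relation $R$, and let $(K,\kappa)$ be nontrivial. Then $G_K$ has a Borel spanning subforest $\fF$ whose connectedness relation is nonamenable and inherits the flow of $R$. In particular, $\fF$ is ergodic.
\end{thm}

By \cite{TTD25}, an mcp forest is amenable exactly when a.e.\ tree has at most two nonvanishing ends. So a.e.\ tree of $\fF$ has at least three. In other words, an arbitrarily small amount of randomness can replace the assumption on ends in the main theorem of \cite{CTT22}.

\subsection{Free actions of $\bF_2$}
The next theorem is the mcp version of the Gaboriau--Lyons theorem.

\begin{thm}\label{thm:F2}
Let $R$ be an ergodic mcp relation and let $(K,\kappa)$ be nontrivial. The following are equivalent.
\begin{enumerate}
\item\label{F2:1} $R$ is nonamenable.
\item\label{F2:2} $R_K$ has an ergodic nonamenable treeable subrelation.
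\item\label{F2:3} $R_K$ contains the orbit relation of an essentially free, ergodic, nonamenable action of $\bF_2$ on $(X_K,\mu_K)$.
\end{enumerate}
Moreover, the subrelations in \eqref{F2:2} and \eqref{F2:3} can be chosen to inherit the flow of $R$.
\end{thm}

\begin{cor}\label{cor:action}
Let $\Gamma\curvearrowright(X,\mu)$ be an essentially free, ergodic, nonamenable nonsingular action of a countable group, and let $(K,\kappa)$ be nontrivial. Then the orbits of the diagonal action $\Gamma\curvearrowright X\times K^\Gamma$ are a.e.\ partitioned into the orbits of an essentially free, ergodic, nonamenable action of $\bF_2$ with the same associated flow as $\Gamma\curvearrowright X$.
\end{cor}

In type $\mathrm{III}$ the action can also be chosen so that no end of its Schreier graph vanishes. This follows by applying the theorem of Poulin \cite{Pou24} to the subrelation in \eqref{F2:2}.

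\subsection{Comparison with the measure preserving case}
For pmp relations, Theorem~\ref{thm:F2} was proved in \cite[Theorem A]{BHI18} for nonatomic $K$, and for all $K$ under additional hypotheses on $R$. Bowen \cite{Bow19} treated all $K$ for Bernoulli shifts of groups, and remarked that the two methods can be combined. We therefore do not claim the pmp case of Theorem~\ref{thm:F2} as new.

If $R$ has a nonamenable subrelation that preserves an equivalent $\sigma$-finite measure, then \cite{BHI18} already gives some nonamenable forest in $R_{[0,1]}$. Such a subrelation exists in types $\mathrm{II}_\infty$ and $\mathrm{III}_\alpha$ with $\alpha<1$. That forest need not lie in a given graph, and it preserves a measure, so it does not inherit a type $\mathrm{III}$ flow. In type $\mathrm{III}_1$ we know of no reduction to \cite{BHI18} at all, and we expect that there is none.

\begin{ques}
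Is there an ergodic nonamenable relation $R$ of type $\mathrm{III}_1$ such that every subrelation of $R_{[0,1]}$ preserving an equivalent $\sigma$-finite measure is amenable?
\end{ques}

From now on $G$, $R$, and $K$ are as in Theorem~\ref{thm:forest}, and $g_1,g_2,\dots$ are Borel involutions listing the edges of $G$. If $R$ has an invariant probability measure equivalent to $\mu$, we take $\mu$ to be that measure.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A reversible walk with a spectral gap}\label{sec:walk}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The first lemma is a form of the isoperimetric criterion of \cite{CFW81,Kai97}. We include the proof.

\begin{lem}\label{lem:iso}
There are a non-null Borel set $A\subseteq X$, a Borel subgraph $H$ of $G|_A$, an integer $D\ge2$, and $h>0$ with the following properties. The degrees of $H$ are at most $D$, we have $\w^x(y)\le D$ whenever $xy\in H$, and every finite subset $F$ of $A$ contained in one class satisfies
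\begin{equation}\label{eq:iso}
\sum_{x\in F}\ \sum_{y\in A\setminus F:\ xy\in H}\min\{\w(x),\w(y)\}\ge h\,\w(F).
\end{equation}
\end{lem}

\begin{proof}
Let $G^{(D)}$ consist of the edges $\{x,g_ix\}$ with $i\le D$ and $1/D\le\w^x(g_ix)\le D$. These graphs increase to $G$, so we may fix $D\ge2$ such that $G^{(D)}$ is nonamenable. Call $F$ a $(B,h)$-F\o lner set if it violates \eqref{eq:iso} for $A=B$ and $H=G^{(D)}|_B$.

Suppose that the lemma is false. Then for every $h>0$ and every non-null $B$, the union of the $(B,h)$-F\o lner sets is non-null, since otherwise we could remove its saturation from $B$ and take $A$ to be the rest. The union of a Borel maximal disjoint family of these sets has the same saturation, so it is non-null as well.

Fix $h$. Starting from $B=X$, repeatedly remove such a union from $B$, taking intersections at limit ordinals. After countably many steps the remainder is null. The removed sets are the classes of a finite Borel equivalence relation $E_h$. Every edge of $G^{(D)}$ outside $E_h$ is counted in the left side of \eqref{eq:iso} for a class that was removed no later than the class of the other endpoint.

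Let $f(x)$ be the sum of $\min\{1,\w^x(y)\}$ over the edges $xy$ counted in this way for $F=[x]_{E_h}$. If $x$ distributes the mass $f(x)$ over $F$ in proportion to the weights, the MTP gives $\int f\,d\mu\le h$. By the MTP again, counting the same edges from their other endpoints gives the same integral. Each term is at least $1/D$, so the set of points incident to an edge of $G^{(D)}\setminus E_h$ has measure at most $2Dh$. By the Borel--Cantelli lemma, the finite relations $\bigcap_{j\ge m}E_{2^{-j}}$ increase to a relation that contains $G^{(D)}$ a.e. This contradicts the choice of $D$.
\end{proof}

Fix $A,H,D,h$ as in the lemma, and let $\nu=\mu|_A/\mu(A)$. Define a Markov kernel on $A$ by
\[
P(x,y):=\frac{\min\{1,\w^x(y)\}}{2D}\quad\text{for }xy\in H,
\]
with the remaining mass placed at $x$. It satisfies $\w(x)P(x,y)=\w(y)P(y,x)$, so the kernel
\[
\wh P(x,y):=\sqrt{\w(x)/\w(y)}\;P(x,y)
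\]
is symmetric. A similar walk on transitive graphs appears in \cite{TT25}. Let $(Z_i)_{i\ge0}$ be the chain with kernel $P$, with expectation $\E_x$ when $Z_0=x$ and $\E_\nu$ when $Z_0$ has law $\nu$. By the MTP, the chain started from $\nu$ is stationary and reversible. Set
\[
\Delta_n:=\max_{0\le i\le n}\bigl|\log\w^{Z_0}(Z_i)\bigr|.
\]
Throughout, the norm of a kernel is its operator norm on $\ell^2$ of a class with the counting measure.

\begin{lem}\label{lem:walk}\hfill
\begin{enumerate}
\item\label{walk:gap} There is $\rho\in(0,1)$ such that $\|\wh P\|\le\rho$ on every class.
\item\label{walk:diff} For all $n\ge1$ we have $\E_\nu\Delta_n\le4\sqrt n\log D$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{Part~\eqref{walk:gap}.} The norm of $\wh P$ equals the norm of $P$ on $\ell^2(\w)$. By \eqref{eq:iso}, the network with conductances $\w(x)P(x,y)$ has expansion constant $\Phi\ge h/2D$. Cheeger's inequality \cite[Theorem 6.7]{LP16}, applied to each component of $H$, bounds this norm by $\sqrt{1-\Phi^2}$.

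\textbf{Part~\eqref{walk:diff}.} We use the forward--backward martingale decomposition of \cite{LZ88}. Write $b=\log D$, $\zeta_j=\log\w^{Z_{j-1}}(Z_j)$, and $q(x)=\E_x\zeta_1$, so that $|\zeta_j|,|q|\le b$. For $0\le i\le n$ let
\[
M_i=\sum_{j=1}^i\bigl(\zeta_j-q(Z_{j-1})\bigr),\qquad M'_i=\sum_{j=n-i+1}^n\bigl(-\zeta_j-q(Z_j)\bigr).
\]
Then $M$ is a martingale for the chain, and by reversibility $M'$ is a martingale for $(Z_n,\dots,Z_0)$. Their increments have variance at most $b^2$. By Doob's inequality, $\max_i|M_i|$ and $\max_i|M'_i|$ each have mean at most $2b\sqrt n$. Since
\[
2\log\w^{Z_0}(Z_i)=M_i-(M'_n-M'_{n-i})+q(Z_0)-q(Z_i),
\]
we get $2\E_\nu\Delta_n\le6b\sqrt n+2b\le8b\sqrt n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Skewed cones}\label{sec:cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $\bT$ be a finite rooted tree with graph metric $d$, and let $\lambda\in(0,1)$. In a given class, each $x\in A$ independently samples a $\mathrm{Uniform}[0,1]$ label $U_x$ and, independently of it, a $\bT$-indexed walk $\phi_x:\bT\to A$. That is, $\phi_x$ sends the root to $x$, and each other vertex takes an independent $P$-step from the position of its parent. A vertex $u\in\bT$ is \textbf{kept} if
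\[
\w^x(\phi_x(v))\,U_x\le\lambda\quad\text{for every $v$ on the path from the root to $u$.}
\]
The \textbf{$(\bT,\lambda)$-cone} $C_x$ is the image under $\phi_x$ of the set of kept vertices. It is empty if $U_x>\lambda$, and otherwise it is a finite $G$-connected set containing $x$.

The \textbf{kernel} of a family $(C_x)$ of random sets is $Q(y,z):=\sum_x\pr(y,z\in C_x)$. The next lemma is the reason for skewing the labels.

\begin{lem}\label{lem:kernel}
For $u,v\in\bT$ and $y,z\in A$ in the same class,
\begin{equation}\label{eq:pair}
\sum_x\pr\bigl(u,v\text{ are kept},\ \phi_x(u)=y,\ \phi_x(v)=z\bigr)\le\lambda\,\wh P^{\,d(u,v)}(y,z).
\end{equation}
In particular, the kernel of the $(\bT,\lambda)$-cones has norm at most $\lambda\Sigma(\bT)$, where $\Sigma(\bT):=\sum_{u,v\in\bT}\rho^{d(u,v)}$.
\end{lem}

\begin{proof}
Given $\phi_x$, the vertices $u$ and $v$ are both kept with probability $\lambda\w(x)/W$, where $W$ is the largest weight visited along the paths from the root to $u$ and to $v$. On the event in \eqref{eq:pair} we have $W\ge\sqrt{\w(y)\w(z)}$. By reversibility,
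\[
\sum_x\w(x)\,\pr\bigl(\phi_x(u)=y,\ \phi_x(v)=z\bigr)=\w(y)P^{d(u,v)}(y,z).
\]
Multiplying by $\lambda/\sqrt{\w(y)\w(z)}$ gives \eqref{eq:pair}. For the last claim, sum over $u,v$ and use Lemma~\ref{lem:walk}.\eqref{walk:gap}.
\end{proof}

We now fix the parameters. Choose an integer $\ell\ge1$ with $\rho^\ell\le1/4$. Let $k$ be a large integer and put $n=\ell k$. Let $\bT_k$ be the binary tree of depth $k$ with every edge subdivided into $\ell$ edges. It has $2^k$ leaves, all at depth $n$, and at most $\ell2^{k+1}$ vertices. Let $\bL_k$ be the path of length $n$, rooted at an endpoint. In either tree, at most $6\cdot2^{j/\ell}$ vertices lie at distance $j$ from a given one. Hence, with $c_\ell:=6\sum_{j\ge0}2^{-j/\ell}$,
\begin{equation}\label{eq:Sigma}
\Sigma(\bT_k)\le c_\ell\,\ell\,2^{k+1},\qquad\Sigma(\bL_k)\le c_\ell(n+1).
\end{equation}

We use four independent families of random sets, and refer to their nonempty members as \textbf{cells}. Cells with different indices are regarded as distinct.
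\begin{itemize}
\item $(C^1_x)_{x\in A}$ and $(C^2_x)_{x\in A}$ are two families of $(\bT_k,3^{-k})$-cones.
\item $(C^3_x)_{x\in A}$ is a family of $(\bL_k,k^{-2})$-cones, called \textbf{links}.
\item $(C^4_x)_{x\in X}$ is the \textbf{sprinkling}. Each $x$ independently draws $J_x\in\bN$ with $\pr(J_x=i)=2^{-i}/k$ for $i\ge1$. We set $C^4_x=\{x,g_{J_x}x\}$ if $J_x\ge1$, and $C^4_x=\emptyset$ otherwise.
\end{itemize}
Let $Q_1,\dots,Q_4$ be their kernels, and let $Q=Q_1+Q_2+Q_3+Q_4$. The kernel $Q_4$ is symmetric with row sums at most $4/k$. Together with Lemma~\ref{lem:kernel} and \eqref{eq:Sigma}, this shows that $\|Q\|\to0$ as $k\to\infty$, uniformly over the classes. We take $k$ so large that
\begin{equation}\label{eq:Q}
\|Q\|\le1/2.
\end{equation}

Next we show that the cutoff leaves enough of the cones. Let $a(y)$ be the probability that $y\in A$ belongs to some cell of the first family. It is the same for the second family.

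\begin{lem}\label{lem:cover}
There is $c>0$, independent of $k$, such that $a(y)\ge c\,(2/3)^k\exp(-2\E_y\Delta_n)$ for all $y\in A$.
\end{lem}

\begin{proof}
Write $\lambda=3^{-k}$. Let $N_x$ be the number of kept leaves $u\in\bT_k$ with $\phi_x(u)=y$. Reversing the path from the root to a leaf, and then using Jensen's inequality, we get
\[
\sum_x\E N_x=\lambda2^k\,\E_y\Bigl[\frac{\w(y)}{\max_{i\le n}\w(Z_i)}\Bigr]\ge\lambda2^k\exp(-\E_y\Delta_n).
\]
By \eqref{eq:pair} with $z=y$ we have $\sum_x\E N_x^2\le\lambda\Sigma(\bT_k)$. The Cauchy--Schwarz inequality now gives
\[
Q_1(y,y)\ge\sum_x\pr(N_x>0)\ge\frac{\lambda4^k}{\Sigma(\bT_k)}\exp(-2\E_y\Delta_n).
\]
The cones are independent and $Q_1(y,y)\le1$, so $a(y)\ge1-e^{-Q_1(y,y)}\ge Q_1(y,y)/2$. By \eqref{eq:Sigma} we may take $c=1/(4c_\ell\ell)$.
\end{proof}

Finally, we check that $K$ carries enough randomness to generate the cells. Here and below, a cone is understood to come with the restriction of its walk to the kept vertices. Changing the base space along the orbits of a single transformation is Stepin's argument \cite{Ste75}; compare \cite[Section 3]{BHI18}.

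\begin{lem}\label{lem:base}
For all large $k$ there are standard probability spaces $K_0,K_1$ and a measure preserving isomorphism of $R_K$ with $R_{K_0\times K_1}$ over $X$, such that the first three families can be realized as Borel functions of the $K_0$-labels, and the sprinkling as a Borel function of the $K_1$-labels.
\end{lem}

\begin{proof}
\textbf{Case 1: $R$ has no invariant probability measure equivalent to $\mu$.} Let $\iota$ be as in Theorem~\ref{thm:quoted}.\eqref{q:hopf}. Giving each point $y$ the sequence of labels of the points $\iota(y,j)$, $j\in\bN$, identifies $R_K$ with $R_{K^\bN}$. The space $K^\bN$ is nonatomic, so we may take $K_0=K_1=[0,1]$. A uniform label at $x$ is enough to sample all the variables attached to $x$.

\textbf{Case 2: $\mu$ is invariant.} Now $\w\equiv1$. So either no vertex of $\bT$ is kept or, with probability $\lambda$, all are. Each step of the walk is determined by a uniform element of $\{1,\dots,2D\}$. Hence the $(\bT,\lambda)$-cones are generated by i.i.d.\ labels of entropy at most
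\[
-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)+\lambda|\bT|\log(2D).
\]
For each of our three families this tends to $0$ as $k\to\infty$, and so does the entropy of $J_x$. Take $k$ so large that the sum of the four entropies is less than $\Ent(K)$. Let $K_1$ be $\bN$ with the law of $J_x$. Let $K_0$ be the product of the other three label spaces with a further space, chosen so that $\Ent(K_0\times K_1)=\Ent(K)$.

Theorem~\ref{thm:quoted}.\eqref{q:orn} gives a shift-equivariant isomorphism $K^\bZ\to(K_0\times K_1)^\bZ$. Apply it to the labels along every orbit of the automorphism from Theorem~\ref{thm:quoted}.\eqref{q:aper}. By equivariance the result does not depend on a choice of origin in the orbit, so it defines the required isomorphism.
\end{proof}

We identify $X_K$ with $X_{K_0\times K_1}$ from now on. Let $S_0\subseteq R_K$ be the smallest equivalence relation for which every cell of the first three families lies in one class. Define $S_1\supseteq S_0$ in the same way using all four families.

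%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A forest spanning the clusters}\label{sec:tree}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $I$ be the bipartite \textbf{incidence graph} in which every cell is joined to each of its points. Let $\tau(x,y)$ be the probability that $x$ and $y$ are connected in $I$, that is, $S_1$-related.

\begin{lem}\label{lem:tau}
For every $x$ we have $\sum_y\tau(x,y)^2\le4$. Moreover, a.s.\ every point lies on finitely many simple cycles of $I$.
\end{lem}

\begin{proof}
A simple path or cycle in $I$ uses distinct cells, and these are independent. So the expected number of simple paths from $x$ to $y\neq x$ through $m$ cells is at most $Q^m(x,y)$, and the expected number of simple cycles through $x$ and $m$ cells is at most $Q^m(x,x)$. By \eqref{eq:Q}, the operator $\sum_{m\ge0}Q^m$ has norm at most $2$. Both claims follow.
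\end{proof}

Two cells can share several points, so Lemma~\ref{lem:tau} does not imply that the subgraph of $G$ formed by the cells has finite blocks. We therefore insert the cells in a well-founded order.

\begin{prop}\label{prop:span}
There is a Borel subforest $\fF_1\subseteq G_K$ whose components are the $S_1$-classes.
\end{prop}

\begin{proof}
Declare two distinct cells adjacent if they lie on a common simple cycle of $I$. Cells are finite, so by Lemma~\ref{lem:tau} this graph is locally finite. Fix a proper Borel coloring of it by $\bN$, and let $E_j$ be the equivalence relation generated by the cells of color less than $j$. We construct increasing Borel subforests $\fF^{(j)}\subseteq G_K$ whose components are the $E_j$-classes, starting from the empty graph $\fF^{(0)}$. Their union is the desired forest.

Let $I_j$ be the bipartite graph that joins each cell of color $j$ to the $E_j$-classes it meets. We claim that $I_j$ is acyclic. Otherwise it has a simple cycle $O_1,C_1,\dots,O_p,C_p$ with $p\ge2$, where the $O_i$ are classes and the $C_i$ are cells. Put $C_0=C_p$. For each $i$, join a point of $C_{i-1}\cap O_i$ to a point of $C_i\cap O_i$ by a simple, possibly trivial, path of $I$ that uses only cells of color less than $j$. These paths are disjoint, because each such cell lies in a single $E_j$-class. Together with $C_1,\dots,C_p$ they form a simple cycle of $I$. This is impossible, since $C_1$ and $C_2$ have the same color.

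Each cell $C$ of color $j$ is $G$-connected. So we can choose edges of $G$ inside $C$ that form a tree on the set of $E_j$-classes meeting $C$. Add all these edges to $\fF^{(j)}$ to obtain $\fF^{(j+1)}$. After the $E_j$-classes are contracted, the new edges form the graph obtained from the forest $I_j$ by replacing the star around each cell with a tree on its neighbors. That graph is a forest, and it connects the same classes as $I_j$. Hence $\fF^{(j+1)}$ is a forest whose components are the $E_{j+1}$-classes.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Nonamenability of the clusters}\label{sec:nonamen}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A finite forest has fewer edges than vertices. We show that the links violate the weighted version of this inequality, with the cells of the first two families playing the role of vertices.

\begin{prop}\label{prop:nonamen}
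For all large $k$, the relation $S_0$ on $X_K$ is nonamenable.
\end{prop}

\begin{proof}
If the last vertex of the link $C^3_x$ is kept, denote its position by $t(x)$. Call $x$ \textbf{good} if
\begin{enumerate}
\item[(a)] the last vertex of $C^3_x$ is kept,
\item[(b)] $x$ lies in a cell of the first family and $t(x)$ lies in a cell of the second, and
\item[(c)] $x$ and $t(x)$ are not connected in $I$ once the cell $C^3_x$ is removed.
\end{enumerate}
We estimate in two ways the quantity
\[
\Theta:=\int\E\Bigl[\mathbf 1_{\{x\text{ is good}\}}\min\{1,\w^x(t(x))\}\Bigr]\,d\nu(x).
\]

\textbf{Lower bound.} Given the walk $(Z_0,\dots,Z_n)$ of the link $C^3_x$, condition (a) holds with probability $k^{-2}\w(Z_0)/\max_i\w(Z_i)$. All other cells are independent of this link, and the first two families are independent of each other. So, given the walk and (a), conditions (b) and (c) hold with probability at least $a(Z_0)a(Z_n)-\tau(Z_0,Z_n)$. Therefore
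\[
\Theta\ge k^{-2}\,\E_\nu\Bigl[\sigma\cdot\bigl(a(Z_0)a(Z_n)-\tau(Z_0,Z_n)\bigr)\Bigr],\qquad\text{where }\ \sigma:=\frac{\min\{\w(Z_0),\w(Z_n)\}}{\max_{i\le n}\w(Z_i)}.
\]
Since $\sigma\ge e^{-2\Delta_n}$, Jensen's inequality, stationarity, and Lemma~\ref{lem:cover} give
\[
\E_\nu\bigl[\sigma\,a(Z_0)a(Z_n)\bigr]\ge\exp\Bigl(-2\E_\nu\Delta_n+2\int\log a\,d\nu\Bigr)\ge c^2(4/9)^k\exp(-6\E_\nu\Delta_n).
\]
We also have $\sigma\le\min\{1,\w(Z_0)/\w(Z_n)\}\le\sqrt{\w(Z_0)/\w(Z_n)}$. Thus, by the Cauchy--Schwarz inequality and Lemma~\ref{lem:tau}, for every $x\in A$
\[
\E_x\bigl[\sigma\,\tau(Z_0,Z_n)\bigr]\le\sum_y\wh P^{\,n}(x,y)\tau(x,y)\le2\rho^n\le2\cdot4^{-k}.
\]
Combining these with Lemma~\ref{lem:walk}.\eqref{walk:diff}, we obtain
\begin{equation}\label{eq:lower}
\Theta\ge k^{-2}\Bigl(c^2(4/9)^k\,D^{-24\sqrt{\ell k}}-2\cdot4^{-k}\Bigr).
\end{equation}

\textbf{Upper bound.} Suppose that $S_0$ is the increasing union of finite Borel equivalence relations $E_m$. For each good $x$ choose points $r_1(x),r_2(x)$ with $x\in C^1_{r_1(x)}$ and $t(x)\in C^2_{r_2(x)}$, and join these two cells by an edge $e_x$. The resulting multigraph on the cells is a forest. Indeed, a cycle through $e_x$ would connect $x$ to $t(x)$ in $I$ without using $C^3_x$, contrary to (c).

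Fix $m$ and retain only the edges $e_x$ with $r_1(x)\,E_m\,r_2(x)$. The components are now finite trees. Choose a root in each tree, and assign every edge to its endpoint farther from the root. Each cell is assigned at most one edge. If $e_x$ is assigned to $C^i_z$, let $x$ send the mass $\min\{1,\w^x(t(x))\}$ to $z$. In the MTP this mass is received with the factor $\w^z(x)$, so it contributes
\[
\min\{\w^z(x),\w^z(t(x))\}\le\max_{y\in C^i_z}\w^z(y),
\]
because $C^i_z$ contains $x$ or $t(x)$. We interpret the maximum over an empty cone as $0$. With $\lambda=3^{-k}$, the maximum is at most $\min\{\lambda/U_z,D^n\}\mathbf 1_{\{U_z\le\lambda\}}$, whose mean is $\lambda(1+n\log D)$. The points $r_1(x)$ and $r_2(x)$ are $S_0$-related, so every edge is retained once $m$ is large. The MTP and monotone convergence give
\begin{equation}\label{eq:upper}
\Theta\le2\cdot3^{-k}(1+\ell k\log D).
\end{equation}

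Since $4/9>1/3>1/4$, the bounds \eqref{eq:lower} and \eqref{eq:upper} are incompatible for large $k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ergodicity and the associated flow}\label{sec:erg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The last ingredient is a version of the familiar ergodicity of Bernoulli extensions. It says that an invariant property of a heavy class cannot depend on fresh labels.

\begin{lem}\label{lem:relerg}
Let $E$ be an mcp relation on a standard probability space $(V,m)$, and let $L$ be a standard probability space. Let $Y\subseteq V$ be Borel, and let $E'\subseteq E|_Y$ be a Borel equivalence relation on $Y$ with heavy classes. If a Borel set $B\subseteq V_L$ lies over $Y$ and is invariant under the lift of $E'$, then $B$ is a.e.\ the lift of a Borel subset of $Y$.
\end{lem}

\begin{proof}
For $x\in Y$ let $f_x$ be the indicator function of $\{\xi\in L^{[x]_E}:(x,\xi)\in B\}$. It depends only on $[x]_{E'}$. Consider its Efron--Stein decomposition \cite{ES81}, that is, the orthogonal sum $f_x=\sum_Ff_{x,F}$ over finite sets $F\subseteq[x]_E$ in which $f_{x,F}$ depends only on the labels in $F$ and has mean zero in each of them. Put
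\[
p(x,z):=\sum_{F\ni z}\frac{\|f_{x,F}\|_2^2}{|F|},\qquad\text{so that}\qquad\sum_zp(x,z)=\operatorname{Var}(f_x)\le1.
\]
By the MTP,
\[
\int_Y\operatorname{Var}(f_x)\,dm(x)=\int\sum_{x\in Y\cap[z]_E}p(x,z)\,\w^z(x)\,dm(z).
\]
The function $p(\cdot,z)$ is constant on the $E'$-classes, which are heavy. So the sum on the right is always $0$ or $\infty$. The left side is finite, and hence both sides vanish. Thus $f_x$ is a.s.\ constant for a.e.\ $x\in Y$.
\end{proof}

To apply the lemma to Maharam extensions, we give $\bR$ the probability measure $\frac12e^{-|s|}ds$. If $r=\w^x(y)$, the weight of $(y,s-\log r)$ relative to $(x,s)$ is then
\begin{equation}\label{eq:maharam}
r\,e^{|s|-|s-\log r|}\ge\min\{1,r^2\}.
\end{equation}
So nonvanishing classes lift to heavy classes. Note also that each Maharam class projects bijectively onto a class of the original relation. Hence taking the Maharam extension commutes with taking a Bernoulli extension.

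\begin{proof}[Proof of Theorem~\ref{thm:forest}]
Fix $k$ large enough for \eqref{eq:Q}, Lemma~\ref{lem:base}, and Proposition~\ref{prop:nonamen}. We view $R_K$ as the Bernoulli extension of $R_{K_0}$ with base $K_1$. The relation $S_0$ is the lift of a relation on $X_{K_0}$, which we also denote by $S_0$.

\textbf{Step 1: the forest.} Let $Y\subseteq X_{K_0}$ be the union of the nonvanishing $S_0$-classes, and let $Y^*\subseteq X_K$ be its lift. The relation $S_0$ is amenable on the complement of $Y^*$. By Proposition~\ref{prop:nonamen}, $Y^*$ is non-null and $S_0|_{Y^*}$ is nonamenable. The classes of $R$ are heavy, so $R_{K_0}$ is ergodic by Lemma~\ref{lem:relerg}. Hence a.e.\ $R_K$-class meets $Y^*$.

Let $Y'$ be the $S_1$-saturation of $Y^*$. Let $\fF$ consist of the restriction to $Y'$ of the forest $\fF_1$ from Proposition~\ref{prop:span}, together with one edge from each point outside $Y'$ to a $G_K$-neighbor that is strictly closer to $Y'$. This is a forest: on a cycle not contained in $Y'$, a point farthest from $Y'$ would have two $\fF$-neighbors that are no farther from $Y'$, and it has only one. Let $S$ be the connectedness relation of $\fF$. It agrees with $S_1$ on $Y'$, and every $S$-class meets $Y^*$. It contains $S_0|_{Y^*}$, so it is nonamenable.

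\textbf{Step 2: invariant sets do not depend on the sprinkling.} Let $B\subseteq X_K\times\bR$ be an $\wt S$-invariant Borel set. Then $B\cap(Y^*\times\bR)$ is $\wt{S_0}$-invariant. By \eqref{eq:maharam}, the $\wt{S_0}$-classes in $Y\times\bR$ are heavy. Lemma~\ref{lem:relerg}, with $E=\wt{R_{K_0}}$ and $L=K_1$, shows that $B\cap(Y^*\times\bR)$ is a.e.\ the lift of a Borel set $B_0\subseteq Y\times\bR$.

\textbf{Step 3: the sprinkling can join any two points.} Saturations of null sets are null. So for a.e.\ class $O$ of $\wt{R_{K_0}}$ the following holds for almost every choice of the $K_1$-labels: a point of $O\cap(Y\times\bR)$ lies in $B_0$ if and only if its lift lies in $B$. Take two points of $O\cap(Y\times\bR)$, and a simple path $x_0,\dots,x_p$ in $G$ between their projections to $X$. With positive probability, $C^4_{x_i}=\{x_i,x_{i+1}\}$ for all $i<p$. On this event the lifts of the two points are $\wt S$-related, so both or neither of them lie in $B$. Hence both or neither of the two points lie in $B_0$.

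It follows that the $\wt{R_{K_0}}$-saturation $B_1$ of $B_0$ agrees a.e.\ with $B_0$ on $Y\times\bR$. The classes of $\wt R$ are heavy by \eqref{eq:maharam}. So Lemma~\ref{lem:relerg}, now with $E'=E=\wt R$ and $L=K_0$, shows that $B_1$ is a.e.\ the lift of a set $B_2\subseteq X\times\bR$, which we may take to be $\wt R$-invariant. The set $B$ and the lift of $B_2$ are both $\wt S$-invariant. They agree a.e.\ on $Y^*\times\bR$, which meets every $\wt S$-class. Therefore they agree a.e., and $S$ inherits the flow of $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:F2}]
If $R$ is amenable, then so is every subrelation of $R_K$. Thus \eqref{F2:3} implies \eqref{F2:1}. Theorem~\ref{thm:forest}, applied to the complete graph on each $R$-class, shows that \eqref{F2:1} implies \eqref{F2:2} with a subrelation that inherits the flow of $R$.

It remains to show that a subrelation $S$ as in \eqref{F2:2} contains a subrelation as in \eqref{F2:3} whose Maharam extension has the same invariant sets. Suppose first that $S$ has no invariant probability measure equivalent to $\mu_K$. By parts \eqref{q:hopf} and \eqref{q:comp} of Theorem~\ref{thm:quoted}, $S$ itself is a.e.\ generated by a free action of $\bF_2$.

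Otherwise, replace $\mu_K$ by the invariant measure. Theorem~\ref{thm:quoted}.\eqref{q:cost} gives a subrelation $S'\subseteq S$ generated by an essentially free ergodic pmp action of $\bF_2$, and such an action is nonamenable. The cocycle is now trivial on $S$, and both $S$ and $S'$ are ergodic. So for both $\wt S$ and $\wt{S'}$ the invariant sets are, up to null sets, the products of $X_K$ with Borel subsets of $\bR$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:action}]
Let $R$ be the orbit relation of $\Gamma\curvearrowright X$. By freeness, the map $(x,\xi)\mapsto\bigl(x,(\xi(\gamma^{-1}x))_{\gamma\in\Gamma}\bigr)$ identifies $R_K$ with the orbit relation of $\Gamma\curvearrowright X\times K^\Gamma$. Now apply Theorem~\ref{thm:F2}.
\end{proof}

\end{document}
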